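\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Exa}[Lem]{Example}
\newtheorem{Rem}[Lem]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Or}{\mathcal O}

\begin{document}

\title{Simplicial volume and entropy for locally symmetric spaces of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The simplicial volume of a closed locally symmetric space of noncompact type is known to be a positive multiple of its volume. Let $M$ be such a space, of dimension $m$, with the Killing metric and with no local factor $\mathbb H^2$ or $SL_3(\R)/SO(3)$. We show that the multiple is $\sqrt{m!}\,e^{O(m)}$, uniformly in the rank, and that the minimal entropy conjecture holds for $M$ up to an absolute constant. As an application, we determine up to an exponential factor the ratio of the simplicial volume to the Euler characteristic.
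\end{abstract}

\section{Introduction}

\subsection{Simplicial volume of locally symmetric spaces}

This paper concerns the size of the simplicial volume in high dimension. If $M$ is a closed oriented manifold of dimension $m$, its simplicial volume is:
$$
\|M\|:=\inf\Big\{\sum|c_i| \;:\; \sum c_i\tau_i \text{ is a real singular cycle representing } [M]\Big\}.
$$
When $M$ is covered by a symmetric space $X$ of noncompact type, the ratio $\|M\|/\Vol(M)$ depends only on $X$ (see \cite{G1} and \cite{T}), and the problem is to determine it. The ratio is known for real hyperbolic spaces, by \cite{G1}, \cite{T} and \cite{HM}, and for $\mathbb H^2\times\mathbb H^2$, by \cite{Bu2}. Its positivity, conjectured by Gromov, was proved by Lafont and Schmidt in \cite{LS}, the case of $SL_3(\R)/SO(3)$ being treated in \cite{Bu1}. The proof in \cite{LS} rests on a Jacobian estimate of Connell and Farb \cite{CF1}, in which the dependence of the constant on $X$ is not controlled. To our knowledge, the order of growth of the ratio as the rank increases has not been determined, even for $SL_\ell(\R)/SO(\ell)$.

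The same constant appears in a second problem. For a metric $g$ on $M$, let $h(g)$ be its volume entropy and set $\Ent(M,g):=h(g)^m\Vol(M,g)$. The minimal entropy conjecture predicts that $\Ent$ is minimized by a locally symmetric metric (see \cite{G2} and \cite{BCG2}). It was proved in rank one in \cite{BCG2}, and for certain products of rank one spaces in \cite{CF2} and \cite{Me}. In higher rank, \cite{CF1} gives the expected inequality up to a factor depending on the space.

\subsection{The main result}

Fix a symmetric space $X$ of noncompact type. We give $X$ the metric $g_0$ induced by the Killing form, so that its Ricci tensor is $-g_0/2$. We say that $X$ is \emph{admissible} if none of its irreducible factors is $\mathbb H^2$ or $SL_3(\R)/SO(3)$. This is the hypothesis of \cite{CF1}.

Our main result is Theorem \ref{Main}, whose constant depends neither on the dimension, nor on the rank, nor on the number of factors.

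\begin{Thm}\label{Main}
There exists an absolute constant $C$ with the following property. Let $M$ be a closed oriented manifold of dimension $m$, covered by an admissible symmetric space $X$. Then:
\begin{itemize}
\item[(i)] we have
$$C^{-m}\sqrt{m!}\;\le\;\frac{\|M\|}{\Vol(M,g_0)}\;\le\;2^{-m/2}\sqrt{m!}\,;$$
\item[(ii)] if $(Y,g)$ is a closed oriented Riemannian manifold of dimension $m$ and $f\colon Y\to M$ is continuous, then
$$|\deg f|\cdot\Ent(M,g_0)\le C^m\Ent(Y,g);$$
\item[(iii)] if $X$ is irreducible, then $C$ can be replaced by $8\sqrt\pi+o(1)$ in (i) and by $4+o(1)$ in (ii), as $m\to\infty$.
\end{itemize}
\end{Thm}

Thus any metric on $M$ having the same volume as $g_0$ has entropy at least $h(g_0)/C$. We will see in Example \ref{SL} that $C=3/2$ works in (ii) for $SL_\ell(\R)/SO(\ell)$ with $\ell$ large. Part (i) settles the order of growth of the ratio. We do not obtain its exact exponential rate, and we do not prove the minimal entropy conjecture itself.

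We use the barycenter method of \cite{BCG2}, in the form given to it in \cite{CF1} and \cite{LS}. It reduces the lower bound in (i), and (ii), to a comparison of two determinants. The idea of compensating each small eigenvalue of one of them by two small eigenvalues of the other is due to Connell and Farb (see also \cite{LW}). Our contribution is Proposition \ref{key}. We perform this compensation with a loss which is only polynomial in the dimension, and we control all the remaining eigenvalues at once by concavity. For this, we take Busemann functions in the direction maximizing the product of the roots, in place of the direction of their sum.

The upper bound in (i) is the simpler half. It follows from the smoothing argument of \cite{G1} and \cite{BCG1}, in which the Cauchy--Binet formula saves a factor $\sqrt{m!}$.

\smallskip

From Theorem \ref{Main} (i) we deduce a statement in which no metric appears.

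\begin{Prop}\label{Application}
There exists an absolute constant $C'$ such that, if $M$ is as in Theorem \ref{Main} and $\chi(M)\ne0$, then:
$$(C')^{-m}\sqrt{m!}\;\le\;\frac{\|M\|}{|\chi(M)|}\;\le\;(C')^m\sqrt{m!}\,.$$
\end{Prop}

\subsection{Notation and Terminology}

Manifolds are connected. The \emph{volume entropy} $h(g)$ of a closed Riemannian manifold is the exponential growth rate of the volume of balls in its universal cover. If $M$ is covered by $X$ and has dimension $m$, then Bishop's inequality gives:
\begin{equation}\label{bishop}
h(g_0)^2\le (m-1)/2.
\end{equation}

We write $X=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. We denote by $\fk\oplus\fp$ the Cartan decomposition of the Lie algebra of $G$. The scalar product is the Killing form on $\fp=T_oX$ and its opposite on $\fk$. For $u,v\in\fp$ we have:
\begin{equation}\label{sym}
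\langle(\ad v)^2u,u\rangle=|[u,v]|^2=\langle(\ad u)^2v,v\rangle,
\qquad \tr\big((\ad v)^2|_\fp\big)=\frac{|v|^2}{2}.
\end{equation}
We denote by $Q_v$ the nonnegative square root of $(\ad v)^2|_\fp$. We refer to \cite{He} and \cite{E} for general facts on symmetric spaces.

We identify a Euclidean space with its dual, and symmetric endomorphisms with bilinear forms. Eigenvalues are listed in increasing order, with multiplicity. If $Q$ is a bilinear form and $U$ is a subspace, $\tr(Q|_U)$ is the trace of the restricted form. The unit sphere of $\R^{k+1}$ is denoted by $S^k$. By Stirling's formula:
\begin{equation}\label{sphere}
\Vol(S^m)=\frac{(2\pi)^{m/2}}{\sqrt{m!}}\,e^{o(m)}.
\end{equation}

\section{Technical background}

\subsection{Restricted roots}

Unless otherwise stated, in this section $X$ is admissible and irreducible, of dimension $n$ and rank $r$. In particular $n\ge3$. Fix a maximal abelian subspace $\fa\subset\fp$. The restricted roots form an irreducible, possibly non-reduced, root system in $\fa$. For any choice of positive roots we have an orthogonal decomposition:
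$$\fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha,$$
and $(\ad u)^2$ acts on $\fp_\alpha$ as $\alpha(u)^2$, for $u\in\fa$. Set $d_\alpha:=\dim\fp_\alpha$ and $d:=\sum_{\alpha>0}d_\alpha=n-r$. By (\ref{sym}):
\begin{equation}\label{killing}
\sum_{\alpha>0}d_\alpha\,\alpha(u)^2=\frac{|u|^2}{2}\quad\text{for every }u\in\fa.
\end{equation}
In particular $0\le Q_v\le1$ for every unit vector $v\in\fp$.

We need three numerical facts. Taking the trace in (\ref{killing}), we get $\sum d_\alpha|\alpha|^2=r/2$. The ratio of the lengths of two roots is at most $2$, hence:
\begin{equation}\label{length}
|\alpha|^2\ge\frac{r}{8d}\quad\text{for every root }\alpha.
\end{equation}
Let $\omega$ be a \emph{fundamental coweight}, i.e. a vector of the basis dual to some system of simple roots. For every root $\alpha$, the number $\alpha(\omega)$ is an integer of absolute value at most $6$ (see the tables in \cite{B}). By (\ref{killing}) we have $|\omega|^2\le72d$, hence:
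\begin{equation}\label{coweight}
|\omega|\le9\sqrt n.
\end{equation}
Finally, the Dynkin diagram is a tree, and the sum of the simple roots along any path is a root. Thus $d\ge r(r+1)/2$, and we get:
\begin{equation}\label{rank}
r\le\sqrt{2n}\qquad\text{and}\qquad d\ge2r.
\end{equation}
Indeed, $d<2r$ would force $(r,d)=(1,1)$ or $(2,3)$, and these are the two excluded spaces.

\begin{Def}
We set:
$$P(X):=\max_{u\in\fa,\ |u|=1}\ \prod_{\alpha>0}|\alpha(u)|^{d_\alpha}.$$
We fix once and for all a unit vector $\xi$ at which the maximum is attained. No root vanishes at $\xi$, and we take as positive roots those with $\alpha(\xi)>0$. We denote by $\Or\subset\fp$ the orbit $\Ad(K)\xi$.
\end{Def}

\begin{Lem}\label{xi}
The following properties hold:
\begin{itemize}
\item[(i)] $P(X)\ge(32n)^{-n/2}$;
\item[(ii)] $\alpha(\xi)\ge n^{-4}$ for every positive root $\alpha$.
\end{itemize}
\end{Lem}

\begin{proof}
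Let $z$ be a standard Gaussian vector in $\fa$ and set $u:=z/|z|$. If $z_1$ is a coordinate of $z$ and $\gamma$ is Euler's constant, then $\E\log|z_1|=-(\gamma+\log2)/2>-\log2$. Moreover $\E\log|z|\le\log\sqrt r$, by Jensen's inequality. Using (\ref{length}), we get for every root $\alpha$:
$$\E\log|\alpha(u)|\ge\log\frac{|\alpha|}{2\sqrt r}\ge-\frac12\log(32d).$$
Hence $P(X)\ge(32d)^{-d/2}\ge(32n)^{-n/2}$, which is (i).

Since $\xi$ is a critical point of $\sum d_\alpha\log|\alpha|$ on the unit sphere, the vector $\sum_{\beta>0}d_\beta\,\beta/\beta(\xi)$ is a multiple of $\xi$. Pairing with $\xi$, we see that it equals $d\cdot\xi$. Let $\alpha$ be a positive root. Among the fundamental coweights of our positive system there is one, say $\omega$, with $\alpha(\omega)\ge1$. As $\beta(\omega)\ge0$ for every $\beta>0$, we get from (\ref{coweight}):
$$\frac1{\alpha(\xi)}\le\sum_{\beta>0}d_\beta\frac{\beta(\omega)}{\beta(\xi)}=d\cdot\langle\xi,\omega\rangle\le9n^{3/2}<n^4.\qedhere$$
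\end{proof}

If $U\subseteq\fa$ is a subspace, let $\alpha_U$ be the orthogonal projection of $\alpha$ to $U$.

\begin{Lem}\label{count}
Fix an integer $k\ge1$ and let $U\subseteq\fa$ be a subspace of dimension $k$. Then:
$$\sum_{\alpha>0,\ |\alpha_U|\ge n^{-4}}d_\alpha\ \ge\ 2k.$$
\end{Lem}

\begin{proof}
Let $V$ be the span of the roots $\alpha$ such that $|\alpha_U|<n^{-4}$. We will use twice that a subspace spanned by roots is spanned by a subset of some system of simple roots (see \cite[Ch.~VI, \S1.7, Proposition 24]{B}).

\smallskip

\emph{First step}. We claim that $\dim V\le r-k$. Otherwise $V\cap U$ contains a unit vector $u$. Write $u=\sum c_i\alpha_i$, where the $\alpha_i$ are linearly independent roots with $|(\alpha_i)_U|<n^{-4}$. Complete the $\alpha_i$ to a basis of $\fa$ consisting of roots, and fix $i$. The hyperplane spanned by the vectors of this basis other than $\alpha_i$ is orthogonal to a fundamental coweight $\omega$. Then $\langle u,\omega\rangle=c_i\alpha_i(\omega)$, and $\alpha_i(\omega)$ is a nonzero integer. By (\ref{coweight}) we get $|c_i|\le9\sqrt n$. It follows that:
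$$1=\sum c_i\alpha_i(u)\le9\sqrt n\cdot r\cdot n^{-4}<1,$$
which is absurd.

\smallskip

\emph{Second step}. We show that the roots outside $V$, taken up to sign, have total multiplicity at least $2k$. This implies the lemma. If $V=0$, it follows from (\ref{rank}). Otherwise, choose a system of simple roots such that $V$ is spanned by a nonempty subset $I$ of it, and fix a vertex of the Dynkin diagram lying in $I$. For each simple root $\alpha\notin I$, let $\alpha'$ be its neighbour on the path to that vertex. As $\alpha$ varies, the roots $\alpha$ and $\alpha+\alpha'$ are distinct, positive for the chosen system, and outside $V$. By the first step there are at least $k$ choices for $\alpha$.
\end{proof}

\subsection{The barycenter map}\label{bary}

We recall the construction of \cite{BCG2}, \cite{CF1} and \cite{LS}, with proofs adapted to our choice of $\xi$. For a Borel probability measure $\mu$ on $\Or$, define the following forms on $\fp$:
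\begin{equation}\label{forms}
H_\mu(u,u):=\int\langle u,v\rangle^2\,d\mu(v),\qquad Q_\mu:=\int Q_v\,d\mu(v).
\end{equation}
Notice that $\tr H_\mu=1$ and $0\le Q_\mu\le1$. If $\mu$ has full support, then $Q_\mu$ is positive definite. Indeed, if $Q_\mu(u,u)=0$, then $u$ commutes with $\Or$. Since $K$ acts irreducibly on $\fp$, the orbit $\Or$ spans $\fp$, and so $u=0$ by (\ref{sym}).

Let $F$ be the $G$-orbit of the point at infinity determined by $\xi$. It is a compact manifold, on which the stabilizer of any $x\in X$ acts transitively. Let $\nu_x$ be the probability measure on $F$ invariant under this stabilizer. For $\theta\in F$, let $B_\theta$ be the Busemann function of $\theta$ vanishing at $o$; it is smooth jointly in $\theta$ and in the point of $X$. If we identify $T_xX$ with $\fp$ by an element of $G$, then $\theta\mapsto v=-\nabla B_\theta(x)$ is a diffeomorphism from $F$ to $\Or$, and the Hessian of $B_\theta$ at $x$ is $Q_v$ (see \cite{CF1}).

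Thus, for $y\in X$, the function $b_y:=\int B_\theta\,d\nu_y(\theta)$ has positive definite Hessian. Its gradient at $y$ is fixed by the stabilizer of $y$, hence it is zero. So $b_y$ is proper and attains its minimum at $y$.

Fix points $x_0,\dots,x_k\in X$. For $a=(a_0,\dots,a_k)\in S^k$, let $\sigma(a)$ be the unique minimum point of $\sum a_j^2\,b_{x_j}$. By the implicit function theorem we get a smooth map:
$$\sigma=\sigma_{x_0,\dots,x_k}\colon S^k\longrightarrow X,$$
the \emph{barycenter map}. It depends $G$-equivariantly on the points $x_j$, and its restriction to $\{a_j=0\}$ is the barycenter map of the points other than $x_j$. If $X$ is reducible, we define $\sigma$ factor by factor.

\begin{Lem}\label{derivative}
Let $X$ be irreducible and fix $a\in S^k$. Let $D$ be the differential of $\sigma$ at $a$. Then there exists a probability measure $\mu$ of full support on $\Or$ such that:
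$$\det(DD^*)^{1/2}\le2^n\,\frac{(\det H_\mu)^{1/2}}{\det Q_\mu}.$$
\end{Lem}

\begin{proof}
We may assume that $\sigma(a)=o$. Identify $F$ with $\Or$ at this point and set $\mu:=\sum a_j^2\nu_{x_j}$. Let $t\in T_aS^k$ and $w\in\fp$. Differentiating the equation $\sum a_j^2\,\nabla b_{x_j}(\sigma(a))=0$, we get:
$$Q_\mu(Dt,w)=2\sum_j a_jt_j\int\langle v,w\rangle\,d\nu_{x_j}(v).$$
By the Cauchy--Schwarz inequality, the right-hand side is at most $2|t|\,H_\mu(w,w)^{1/2}$. Hence $Q_\mu DD^*Q_\mu\le4H_\mu$, and we take determinants.
\end{proof}

The last ingredient is a compactly supported version of the maps to the sphere of $L^2$ used in \cite{BCG1}.

\begin{Lem}\label{partition}
Let $(Y,g)$ be a closed Riemannian manifold of dimension $m$, with universal cover $\widetilde Y$ and fundamental group $\Gamma$. Fix $s>h(g)$. Then there exist smooth compactly supported functions $a_\gamma$ on $\widetilde Y$, for $\gamma\in\Gamma$, such that $a_\gamma(y)=a_1(\gamma^{-1}y)$ and $\sum a_\gamma^2=1$, and such that the map $a=(a_\gamma)$ satisfies:
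$$\Jac(a):=\det(da^*\,da)^{1/2}\le\Big(\frac{s}{2\sqrt m}\Big)^m.$$
\end{Lem}

\begin{proof}
Choose $h(g)<t<t'<s$. Smoothing the distance to a point, we get a smooth function $\delta$ on $\widetilde Y$ which differs from it by at most $1$ and has $|d\delta|\le t'/t$. Set $\psi_\gamma(y):=e^{-t\delta(\gamma^{-1}y)/2}$. Since $t>h(g)$, the series $\sum\psi_\gamma^2$ converges uniformly on compact sets.

For $\varepsilon>0$, let $\kappa\ge0$ be a smooth function on $[0,\infty)$, vanishing near $0$, with $0\le\kappa'\le1$ and $\kappa(x)\ge x-\varepsilon$. The functions $\varphi_\gamma:=\kappa\circ\psi_\gamma$ have compact support, and $|d\varphi_\gamma|\le t'\psi_\gamma/2$. As $\varepsilon\to0$, the $\Gamma$-invariant function $\sum\varphi_\gamma^2/\sum\psi_\gamma^2$ tends uniformly to $1$. Set $a_\gamma:=\varphi_\gamma/(\sum\varphi_\gamma^2)^{1/2}$. For $\varepsilon$ small we get:
$$\sum|da_\gamma|^2\le\frac{\sum|d\varphi_\gamma|^2}{\sum\varphi_\gamma^2}\le\frac{s^2}4.$$
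We conclude by the inequality of arithmetic and geometric means.
\end{proof}

\section{Locally symmetric spaces of arbitrary rank}

\subsection{The estimate of the Jacobian}

In this section we bound the quotient appearing in Lemma \ref{derivative}. Up to Proposition \ref{key}, the space $X$ is admissible and irreducible, of dimension $n$ and rank $r$. Fix a probability measure $\mu$ on $\Or$ and write $H:=H_\mu$ and $Q:=Q_\mu$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $H$ and $q_1\le\dots\le q_n$ those of $Q$.

For $v\in\Or$, the kernel of $Q_v$ has dimension $r$. The other eigenvalues of $Q_v$ are the numbers $\alpha(\xi)$, with multiplicities $d_\alpha$. Their product is $P(X)$, and by Lemma \ref{xi} each of them is at least $n^{-4}$.

\begin{Lem}\label{matching}
For every $k=1,\dots,r$ we have $\lambda_{2k}\le n^{16}q_k$.
\end{Lem}

\begin{proof}
Set $q:=q_k$. Since $\lambda_{2k}\le1$, we may assume that $n^5q\le1/2$. Let $U_0\subset\fp$ be a subspace of dimension $k$ on which $Q\le q$.

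\smallskip

\emph{First step}. We move $U_0$ into a flat. Since $\int\tr(Q_v|_{U_0})\,d\mu(v)\le kq$, there exists $v_0\in\Or$ such that $\tr(Q_{v_0}|_{U_0})\le kq$. Acting by $K$, we may assume that $v_0=\xi$. Let $u\in U_0$ be a unit vector, and write $u=u'+u''$ with $u'\in\fa$ and $u''\perp\fa$. Then:
$$|u''|^2\le n^4Q_\xi(u,u)\le n^4kq\le n^5q\le\frac12.$$
Hence $|u'|^2\ge1/2$, and the projection $U$ of $U_0$ to $\fa$ has dimension $k$. Since $Q\le1$, we also have:
$$Q(u',u')\le2Q(u,u)+2|u''|^2\le4n^5q.$$
Therefore $Q\le8n^5q$ on $U$.

\smallskip

\emph{Second step}. We find a subspace of dimension at least $2k$ on which $H$ is small. Let $e_1,\dots,e_k$ be an orthonormal basis of $U$, and set $T:=\sum(\ad e_i)^2|_\fp$. Then $T$ vanishes on $\fa$ and acts on $\fp_\alpha$ as $|\alpha_U|^2$. Let $W$ be the sum of the $\fp_\alpha$ such that $|\alpha_U|\ge n^{-4}$. By Lemma \ref{count} we have $\dim W\ge2k$.

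Let $w\in W$ be a unit vector and $v\in\Or$. Using (\ref{sym}) and $Q_v^2\le Q_v$, we get:
$$n^{-8}\langle w,v\rangle^2\le\langle Tv,v\rangle=\sum_i\langle Q_v^2e_i,e_i\rangle\le\sum_iQ_v(e_i,e_i).$$
Integrating and using the first step, we obtain:
$$H(w,w)\le n^8\cdot k\cdot8n^5q\le n^{16}q.$$
The lemma follows from the min-max principle.
\end{proof}

\begin{Lem}\label{concave}
We have:
$$q_1\cdots q_r\le e\,(2n^6)^r\,\frac{\det Q}{P(X)}.$$
\end{Lem}

\begin{proof}
\emph{First step}. We claim that $q_{r+1}\ge n^{-5}$. Let $U$ be a subspace of dimension $r+1$ on which $Q\le q_{r+1}$. For each $v\in\Or$, it contains a unit vector orthogonal to the kernel of $Q_v$, hence $\tr(Q_v|_U)\ge n^{-4}$. Integrating, we get $(r+1)q_{r+1}\ge n^{-4}$, and the claim follows.

\smallskip

\emph{Second step}. Set $\eta:=n^{-6}$. The function $\log\det$ is concave on positive definite forms, and $\det(Q_v+\eta)\ge\eta^rP(X)$ for every $v\in\Or$. Hence:
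$$\det(Q+\eta)\ge\eta^rP(X).$$
On the other hand, $q_j+\eta\le2$ for $j\le r$, while $q_j+\eta\le(1+1/n)q_j$ for $j>r$ by the first step. Thus:
$$\eta^rP(X)\le2^r\,e\;q_{r+1}\cdots q_n.$$
We conclude by multiplying both sides by $q_1\cdots q_r$.
\end{proof}

\begin{Def}
If $X$ is admissible and irreducible, we set:
$$J(X):=\frac{n^{26r}}{n^{n/2}\,P(X)}.$$
If $X$ is admissible with irreducible factors $X_i$, we set $J(X):=\prod J(X_i)$.
\end{Def}

\begin{Prop}\label{key}
Let $X$ be admissible and irreducible. Then for every probability measure $\mu$ on $\Or$ we have:
$$(\det H_\mu)^{1/2}\le J(X)\det Q_\mu.$$
\end{Prop}

\begin{proof}
By (\ref{rank}) we have $n-2r\ge r\ge1$. Since $\tr H=1$:
$$(\lambda_{2r+1}\cdots\lambda_n)^{1/2}\le(n-2r)^{-(n-2r)/2}\le e^r\,n^{r-n/2}.$$
By Lemmas \ref{matching} and \ref{concave}:
$$(\lambda_1\cdots\lambda_{2r})^{1/2}\le\lambda_2\lambda_4\cdots\lambda_{2r}\le n^{16r}q_1\cdots q_r\le e\,2^r\,n^{22r}\,\frac{\det Q}{P(X)}.$$
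We multiply the two inequalities and use that $e(2e)^r\le27^r\le n^{3r}$.
\end{proof}

\begin{Thm}\label{jacobian}
Let $X$ be an admissible symmetric space of dimension $m$. Then the following properties hold:
\begin{itemize}
\item[(i)] if $D$ is the differential of a barycenter map $\sigma\colon S^k\to X$ at any point, then $\det(DD^*)^{1/2}\le2^mJ(X)$;
\item[(ii)] $J(X)\le C_0^m$, for an absolute constant $C_0$;
\item[(iii)] if $X$ is irreducible, then $J(X)\le32^{m/2}\,m^{26\sqrt{2m}}$.
\end{itemize}
\end{Thm}

\begin{proof}
Let $D_i$ be the components of $D$ along the irreducible factors of $X$. The diagonal blocks of the nonnegative form $DD^*$ are the $D_iD_i^*$, so that $\det(DD^*)\le\prod\det(D_iD_i^*)$ by Fischer's inequality. Then (i) follows from Lemma \ref{derivative} and Proposition \ref{key}.

Property (iii) follows from Lemma \ref{xi} (i) and (\ref{rank}). Applying it to each factor, we get (ii) with $C_0:=\sqrt{32}\,\sup_{n\ge3}n^{26\sqrt{2/n}}<\infty$.
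\end{proof}

\subsection{Simplicial volume and entropy}

\begin{proof}[Proof of Theorem \ref{Main}]
Write $M=\Lambda\backslash X$. Volume, simplicial volume and $\Ent$ are multiplied by the degree under finite covers. We may therefore replace $\Lambda$ by its finite index subgroup $\Lambda\cap G$. For (ii), we pull this cover back to $Y$ and add up the inequalities for its connected components. So assume that $\Lambda\subset G$.

\smallskip

\emph{First step}. We prove the lower bound in (i), by straightening as in \cite{LS}. Identify the standard $k$-simplex with the part of $S^k$ where all coordinates are nonnegative, by radial projection. To a singular simplex of $X$ with vertices $x_0,\dots,x_k$, associate the restriction of $\sigma_{x_0,\dots,x_k}$ to this part. The operation commutes with faces and with $\Lambda$. It induces a chain map on the singular complex of $M$ which does not increase the $\ell^1$-norm, and geodesic homotopies show that it is chain homotopic to the identity.

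By Theorem \ref{jacobian} (i), the integral of the volume form over a straightened $m$-simplex has absolute value at most $2^mJ(X)\cdot2^{-m-1}\Vol(S^m)$. Integrating over a straightened fundamental cycle, we get:
\begin{equation}\label{lower}
\Vol(M,g_0)\le\tfrac12\,J(X)\Vol(S^m)\,\|M\|.
\end{equation}
We conclude by (\ref{sphere}) and Theorem \ref{jacobian} (ii).

\smallskip

\emph{Second step}. We prove the upper bound in (i). Let $\Delta$ be the simplicial complex whose simplices are the finite nonempty subsets of $\Lambda$, and let $t_\gamma$ be its barycentric coordinates. It is contractible, and the torsion-free group $\Lambda$ acts freely on it. Thus $\Lambda\backslash\Delta$ is homotopy equivalent to $M$.

Fix $\varepsilon>0$. By Gromov's duality principle \cite{G1}, the class in $H^m(M,\R)$ taking the value $1$ on $[M]$ is represented by a singular cocycle bounded by $b:=\|M\|^{-1}+\varepsilon$. Evaluating it on straightened simplices with vertices in $\Lambda\cdot o$ and alternating, we represent the same class by a $\Lambda$-invariant alternating cocycle $c\colon\Lambda^{m+1}\to\R$ with $|c|\le b$. By the simplicial de Rham theorem (see \cite{D}), it is also represented by the Whitney form:
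$$\sum_{\gamma_0,\dots,\gamma_m}c(\gamma_0,\dots,\gamma_m)\;t_{\gamma_0}\,dt_{\gamma_1}\wedge\dots\wedge dt_{\gamma_m}.$$

Fix $s>h(g_0)$ and apply Lemma \ref{partition} to $(M,g_0)$. The equations $t_\gamma=a_\gamma^2$ define an equivariant map $X\to\Delta$. The pull-back of the Whitney form descends to a form $\Omega$ on $M$ with $\int_M\Omega=1$. By the Cauchy--Schwarz inequality and the Cauchy--Binet formula:
\begin{align*}
|\Omega|&\le b\,2^m\sum_{\gamma_1,\dots,\gamma_m}|a_{\gamma_1}\cdots a_{\gamma_m}|\;|da_{\gamma_1}\wedge\dots\wedge da_{\gamma_m}|\\
&\le b\,2^m\Big(\sum_{\gamma_1,\dots,\gamma_m}|da_{\gamma_1}\wedge\dots\wedge da_{\gamma_m}|^2\Big)^{1/2}=b\,2^m\sqrt{m!}\,\Jac(a).
\end{align*}
We integrate, and let $\varepsilon\to0$ and $s\to h(g_0)$. Using (\ref{bishop}), we get:
$$\|M\|\le\sqrt{m!}\,\Big(\frac{h(g_0)}{\sqrt m}\Big)^m\Vol(M,g_0)\le2^{-m/2}\sqrt{m!}\,\Vol(M,g_0).$$

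\emph{Third step}. We prove (ii). Fix $s>h(g)$ and apply Lemma \ref{partition} to $(Y,g)$. Let $\Phi\colon\widetilde Y\to X$ send $y$ to the barycenter of the points $f_*(\gamma)\cdot o$ with weights $a_\gamma(y)^2$. Locally only finitely many $a_\gamma$ are nonzero, so $\Phi$ is locally of the form $\sigma\circ a$ for a barycenter map $\sigma$. Hence $\Phi$ is smooth, and by Theorem \ref{jacobian} (i):
$$|\det d\Phi|\le2^mJ(X)\,\Jac(a)\le J(X)\Big(\frac{s}{\sqrt m}\Big)^m.$$
The map $\Phi$ is $f_*$-equivariant and $X$ is contractible, so $\Phi$ descends to a map $Y\to M$ homotopic to $f$. Integrating and letting $s\to h(g)$, we get:
\begin{equation}\label{degree}
|\deg f|\cdot\Vol(M,g_0)\le J(X)\,m^{-m/2}\Ent(Y,g).
\end{equation}
By (\ref{bishop}), it follows that $|\deg f|\cdot\Ent(M,g_0)\le2^{-m/2}J(X)\Ent(Y,g)$. We conclude by Theorem \ref{jacobian} (ii).

\smallskip

\emph{Fourth step}. We prove (iii). If $X$ is irreducible, then $J(X)\le32^{m/2}e^{o(m)}$ by Theorem \ref{jacobian} (iii). Then (\ref{lower}) and (\ref{sphere}) give the constant $\sqrt{32\cdot2\pi}+o(1)$ in (i), and the third step gives the constant $\sqrt{32/2}+o(1)$ in (ii).
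\end{proof}

\begin{Exa}\label{SL}
Fix an integer $\ell\ge4$ and let $X=SL_\ell(\R)/SO(\ell)$. Then $r=\ell-1$, $d=\ell(\ell-1)/2$ and $m=d+r$. The positive roots $\alpha_{ij}$, for $1\le i<j\le\ell$, have multiplicity $1$. Let $u$ be the unit vector in the direction of their sum. Then $\alpha_{ij}(u)=t(j-i)$, where $t^2\sum(j-i)^2=1/2$ by (\ref{killing}). The entropy is the length of the sum of the positive roots, so that:
$$h(g_0)=\sum_{i<j}\alpha_{ij}(u)=\frac{t\,d\,(\ell+1)}3.$$
Since $\int_0^12(1-x)\log x\,dx=-3/2$, we have as $\ell\to\infty$:
$$P(X)\ge\prod_{i<j}t(j-i)=\big(t\,\ell\,e^{-3/2}\big)^de^{o(m)}=\Big(\frac{3\,h(g_0)}{e^{3/2}\,m}\Big)^me^{o(m)}.$$
Then (\ref{degree}) gives Theorem \ref{Main} (ii) with the constant $e^{3/2}/3+o(1)$, and $e^{3/2}/3<3/2$. Thus, for $\ell$ large, every metric on $M$ having the same volume as $g_0$ has entropy at least $\frac23h(g_0)$.
\end{Exa}

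\begin{Rem}
For $\mathbb H^2$ and $SL_3(\R)/SO(3)$ we have $d=2r-1$, and Lemma \ref{count} fails for $U=\fa$. The ratio $\|M\|/\Vol(M)$ is positive for these two spaces, by \cite{G1} and \cite{Bu1}, and the second step above applies to them with any straightening. After enlarging $C$, Theorem \ref{Main} (i) is therefore valid for every irreducible $X$. Our argument does not cover products with arbitrarily many such factors.
\end{Rem}

\subsection{The Euler characteristic}

To prove Proposition \ref{Application}, we compare $\chi(M)$ with the volume of $M$.

\begin{Lem}\label{euler}
There exists an absolute constant $C_1$ with the following property. Let $M$ be a closed oriented manifold of dimension $m$, covered by a symmetric space $X$ of noncompact type. If $\chi(M)\ne0$, then:
$$C_1^{-m}\le\frac{|\chi(M)|}{\Vol(M,g_0)}\le(2\pi)^{-m/2}.$$
\end{Lem}

\begin{proof}
Since $\chi(M)\ne0$, the dimension is even, say $m=2l$.

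\smallskip

\emph{First step}. We prove the lower bound. Let $X_u$ be the simply connected compact dual of $X$, with the dual metric. Its curvature tensor is the opposite of that of $X$. By the Chern--Gauss--Bonnet theorem, the quotient in the statement equals $|\chi(X_u)|/\Vol(X_u)$. In particular $|\chi(X_u)|\ge1$. The Ricci curvature of $X_u$ is $1/2$, so Bishop's inequality gives $\Vol(X_u)\le(2m-2)^{m/2}\Vol(S^m)$. This is at most $C_1^m$, by (\ref{sphere}).

\smallskip

\emph{Second step}. We write the Euler form as a Gaussian integral. Let $(k_a)$ be an orthonormal basis of $\fk$. Set $A_a:=\ad k_a|_\fp$, and let $\omega_a$ be the $2$-form $\langle A_a\,\cdot\,,\cdot\,\rangle$. Up to sign, the curvature form of $X$ is $\sum\omega_aA_a$. In multi-index notation, write:
$$p(z):=\Pf\Big(\sum z_aA_a\Big)=\sum_{|I|=l}p_Iz^I.$$
We have $(\sum z_a\omega_a)^l=\pm\,l!\,p(z)\,\mathrm{vol}$, hence $\omega^I=\pm I!\,p_I\,\mathrm{vol}$, with a sign independent of $I$. So the Pfaffian of the curvature form is $\pm\sum I!\,p_I^2\,\mathrm{vol}$. Let the $z_a$ be independent standard complex Gaussian variables and set $A:=\sum z_aA_a$. By the Chern--Gauss--Bonnet theorem:
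$$(2\pi)^l\,\frac{|\chi(M)|}{\Vol(M,g_0)}=\sum I!\,p_I^2=\E|p(z)|^2=\E|\det A|\le m^{-l}\,\E(Z^l),$$
where $Z:=\tr(AA^*)$.

\smallskip

\emph{Third step}. We show that $\E(Z^l)\le m^l$, which completes the proof. Let $\tau_a$ be the eigenvalues of the Hermitian form $Z$. They lie in $[0,1]$, because for $k\in\fk$ the number $|k|^2$ is the squared Hilbert--Schmidt norm of $\ad k$ on $\fk\oplus\fp$. If $(e_i)$ is an orthonormal basis of $\fp$, then by (\ref{sym}):
$$\sum\tau_a=\sum_{i,j}|[e_i,e_j]|^2=\frac m2=l.$$
Hence the coefficients of the power series:
$$\E(e^{xZ})=\prod_a(1-x\tau_a)^{-1}=\exp\Big(\sum_{j\ge1}\frac{x^j}j\sum_a\tau_a^j\Big)$$
are bounded by those of $(1-x)^{-l}$. It follows that $\E(Z^l)\le l(l+1)\cdots(2l-1)\le m^l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Application}]
Divide the inequalities of Theorem \ref{Main} (i) by those of Lemma \ref{euler}.
\end{proof}

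\end{document}
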